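\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\fy}{\varphi}

\title[Blow-up or scattering for supercritical wave maps]{Blow-up or scattering for supercritical equivariant wave maps and Yang--Mills fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study equivariant wave maps from $\R^{1+d}$ into a sphere, for all $d\ge3$ and all equivariance classes, and equivariant Yang--Mills fields in five or more space dimensions. These equations are energy-supercritical. We prove that a smooth solution of finite energy either blows up in finite time or scatters. No bound on a critical norm is assumed. In particular, all such data with nonzero winding blow up in finite time. We also prove that a scale invariant weighted energy grows at least like $|\log(T-t)|$ at every blow-up time $T$. This rate is optimal, and it forces the critical Sobolev norm to diverge. Both results come from an $\e$-regularity theorem, whose proof uses a rigidity theorem in the spirit of the one proved by Kenig, Lawrie, Liu and Schlag for exterior wave maps.
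\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large data dynamics of the Cauchy problem
\begin{equation}\label{eq}
\begin{split}
&\psi_{tt}-\psi_{rr}-\frac{d-1}{r}\psi_r+\frac{f(\psi)}{r^2}=0,\qquad r>0,\\
&\psi(t,0)=0,\qquad (\psi,\psi_t)|_{t=0}=(\psi_0,\psi_1).
\end{split}
\end{equation}
Here $d\ge3$ is an integer and $f=W'$ is given by one of two models.
\begin{itemize}
\item[(WM)] $W(\psi)=\frac k2\sin^2\psi$, where $k=\ell(\ell+d-2)$ and $\ell\ge1$ is an integer. Let $\omega:\Sp^{d-1}\to\Sp^{M-1}$ have spherical harmonics of degree $\ell$ as components. Then \eqref{eq} says that $\phi=(\omega\sin\psi,\cos\psi)$ is a wave map from $\R^{1+d}$ to $\Sp^M$. The case $\ell=1$, $M=d$ is called corotational.
\item[(YM)] $W(\psi)=\frac d4\psi^2(2-\psi)^2$. Then \eqref{eq} is the equivariant Yang--Mills equation in $d+2$ space dimensions. Here we put $\ell=2$ and $k=2d$.
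\end{itemize}
In both cases $f'(0)=k=\ell(\ell+d-2)$. The conserved energy is
\[
E=\int_0^\infty e\,r^{d-1}\,dr,\qquad e:=\frac12(\psi_t^2+\psi_r^2)+\frac{W(\psi)}{r^2}.
\]
A zero of $W$ is called a \emph{vacuum}. If $E<\infty$, then $m:=\lim_{r\to\infty}\psi_0(r)$ exists and is a vacuum. We say that the data have \emph{nonzero winding} if $m\neq0$. For corotational maps into $\Sp^3$, the integer $m/\pi$ is the topological degree.

Put $D:=d+2\ell$. We call the data \emph{admissible} if $E<\infty$, if $r^{-\ell}\psi_0$ and $r^{-\ell}\psi_1$ are smooth radial functions on $\R^D$, and if
\[
\p_r^{j+1}\psi_0,\ \p_r^j\psi_1\in L^2((1,\infty),r^{d-1}dr)\qquad\text{for all }j\ge0.
\]
Admissible data have a unique smooth evolution on a maximal interval $[0,T_+)$.

Two features of \eqref{eq} are important here. First, the rescaled solution $\psi(t/\la,r/\la)$ has energy $\la^{d-2}E$. The problem is therefore supercritical: a large excursion of $\psi$ on a small scale costs almost no energy. Second, the only stationary solutions of finite energy are constants. Derrick's scaling argument \cite{Der} thus suggests that data with nonzero winding must collapse. This is the picture of cosmological textures in \cite{TS}, and it agrees with the simulations of Bizo\'n, Chmaj and Tabor \cite{BCT}. Scaling alone, however, rules out neither a solution that oscillates forever nor one that shrinks in infinite time.

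Small data scatter, by Shatah and Tahvildar-Zadeh \cite{STZ}. Self-similar blow-up was found by Shatah \cite{Sh} and, in higher dimensions and for (YM), in \cite{CST}. Its stability was proved in a series of works including \cite{Don,DonYM,CDG,Gl}, and blow-up at other rates was constructed for $d\ge7$ in \cite{GIN}. All of these results concern solutions close to a known one. For general large data the closest earlier result is that of Dodson and Lawrie \cite{DL}. They treat (WM) with $d=3$, $\ell=1$, and show that a solution which \emph{is assumed} to stay bounded in the critical Sobolev space is global and scatters. For the radial supercritical power nonlinearity on $\R^3$, the analogous theorem is due to Duyckaerts, Kenig and Merle \cite{DKM14}, and Duyckaerts and Roy \cite{DR} showed that otherwise the critical norm tends to infinity.

Our first result needs no such assumption. To our knowledge it is new in every dimension.

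\begin{thm}\label{thm:A}
Let $\psi$ solve \eqref{eq} with admissible data. Then either $T_+<\infty$, or $m=0$ and $\psi$ scatters as $t\to\infty$. In particular, all admissible data with nonzero winding blow up in finite time.

If moreover $(\psi_0,\psi_1)=(m,0)$ for $r\ge R$, then either $T_+=\infty$ or
\[
T_+\le\max\big(3R,\ CE^{\frac1{d-2}}\big),
\]
where $C$ depends only on the equation.
\end{thm}

Scattering means that there is a radial free wave $\Psi_L$ on $\R^{1+D}$ such that
\[
\big\|\nabla_{t,x}\big(r^{-\ell}\psi-\Psi_L\big)(t)\big\|_{H^s(\R^D)}\to0\quad\text{as }t\to\infty,\qquad\text{for every }s\ge0.
\]
The second result concerns the scale invariant weighted energy
\[
Q(t):=\int_0^\infty e(t,r)\,r\,dr .
\]

\begin{thm}\label{thm:B}
There is $c>0$, depending only on the equation, such that every solution with admissible data and $T_+<\infty$ satisfies
\[
\liminf_{t\to T_+}\frac{Q(t)}{|\log(T_+-t)|}\ge c.
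\]
\end{thm}

For (WM), $Q$ is a multiple of $\int|\nabla_{t,x}\phi|^2|x|^{2-d}dx$. Hardy's inequality then gives
\[
\|\nabla_{t,x}\phi(t)\|_{\dot H^{\frac d2-1}(\R^d)}\gtrsim|\log(T_+-t)|^{\frac12}
\]
for \emph{all} $t$ close to $T_+$. For (YM) the same bound holds for the curvature in $\dot H^{\frac d2-1}(\R^{d+2})$. Logarithmic lower bounds for a critical norm go back to Merle and Rapha\"el \cite{MR} for the Schr\"odinger equation.

\begin{remark}
Take (WM) with $d=3$, $\ell=1$. The solution $2\arctan(r/(T-t))$ of \cite{Sh,TS}, with its data modified for $r\ge2T$ so as to be admissible, has $Q(t)\simeq|\log(T-t)|$. So the rate in Theorem~\ref{thm:B} cannot be improved. The solution $2\arctan(r/(1+t))$ is global, has $m=\pi$, and has infinite energy. So Theorem~\ref{thm:A} fails without the hypothesis $E<\infty$. Unlike \cite{DL}, we work only with smooth data of finite energy.
\end{remark}

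Both theorems follow from an $\e$-regularity statement, Theorem~\ref{thm:eps}. For the harmonic map heat flow, $\e$-regularity is due to Struwe \cite{St}, and Chen and Ding \cite{CD} used it to prove blow-up for topological reasons. That theory rests on a monotonicity formula, and no counterpart is known for \eqref{eq}.

We use instead the principle that a non-radiating solution is stationary, as in the rigidity argument of Kenig, Lawrie, Liu and Schlag \cite{KLLS}, which builds on \cite{DKM13,KLS}; see \cite{Je} for recent related work on the Skyrme model. For (WM) with $d=3$, posed on $r\ge1$, they show that a solution with pre-compact trajectory is stationary. An exterior energy estimate determines the solution near infinity up to finitely many coefficients. An induction on the rate of decay removes all of them except that of the Newton potential. The solution then agrees with a stationary one, and the inner boundary condition identifies it.

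Our argument differs in two ways. We have no compactness of the trajectory, so we average in time. In place of the exterior estimate we then use a Carleman inequality that holds in even dimensions too (Section~\ref{sec:ext}). Also, we apply the rigidity theorem (Section~\ref{sec:rig}) at every small scale. It shows that the origin cannot store energy, and this drives a Campanato iteration (Section~\ref{sec:eps}) in the style of \cite{Lin}.

\section{Preliminaries}

Implicit constants depend only on the equation unless we say otherwise. Both models have symmetries that move any vacuum to $0$, namely $\psi\mapsto\psi-m$ for (WM) and $\psi\mapsto2-\psi$ for (YM). We use them freely. After doing so, the value of $\psi$ on the axis $r=0$ is some vacuum, not necessarily $0$. In both models $W(\psi)$ is at least a constant times the squared distance from $\psi$ to the set of vacua.

\subsection{Stationary solutions}

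\begin{lemma}\label{lem:static}
Let $\psi(r)$ be a stationary solution of the differential equation in \eqref{eq} on $(0,\infty)$. If $\psi(\infty)=0$ and $\int_0^\infty\psi_r^2r^{d-1}dr<\infty$, then $\psi\equiv0$.
\end{lemma}

\begin{proof}
Let $H=\frac12r^2\psi_r^2-W(\psi)$. Then
\[
H'=-(d-2)r\psi_r^2,\qquad (r^{2d-4}H)'=-2(d-2)r^{2d-5}W(\psi)\le0.
\]
Since $H\to0$ along a sequence $r\to\infty$, we have $H\ge0$. If $H(r_1)>0$, then $\psi_r^2\ge2H/r^2\gtrsim r^{2-2d}$ for $r\le r_1$, and the integral diverges. So $H\equiv0$, and hence $\psi_r\equiv0$.
\end{proof}

\subsection{Reduction to a wave equation in high dimensions}

Write $f(\psi)=k\psi+N(\psi)$. On bounded sets $|N'(\psi)|\lesssim|\psi|^\gamma$, with $\gamma=2$ for (WM) and $\gamma=1$ for (YM). The radial function $\Psi=r^{-\ell}\psi$ on $\R^{1+D}$ solves
\begin{equation}\label{lift}
\Psi_{tt}-\Delta\Psi=-|x|^{-\ell-2}N(|x|^\ell\Psi).
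\end{equation}
The right side is a smooth function of $(x,\Psi)$, because $N$ is odd for (WM) and $\ell=2$ for (YM). We write
\[
\|w(t)\|_\HH^2:=\int_0^\infty\Big(w_t^2+w_r^2+\frac{kw^2}{r^2}\Big)r^{d-1}dr\simeq\|\nabla_{t,x}(r^{-\ell}w)(t)\|_{L^2(\R^D)}^2 .
\]
By Cauchy--Schwarz, $|w(t,r)|\lesssim r^{-\frac{d-2}2}\|w(t)\|_\HH$, and likewise
\begin{equation}\label{strauss}
|\psi(t,r)-m|\lesssim E^{\frac12}r^{-\frac{d-2}2}.
\end{equation}

We use the classical local theory, see for instance \cite{SS}. Near the axis it follows from energy estimates and Moser's inequality for \eqref{lift}. Away from the axis, \eqref{eq} is a semilinear equation in one space dimension whose solution is bounded by \eqref{strauss}.

\begin{prop}\label{prop:lwp}
Admissible data have a unique solution for which $\Psi$ is smooth on $[0,T_+)\times\R^D$. It conserves $E$ and $m$. It remains admissible, with the norms in the definition locally bounded in $t$. If $T_+<\infty$, then $\Psi$ is unbounded on $[0,T_+)\times\{|x|\le1\}$.
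\end{prop}

\subsection{Null coordinates}

As in \cite{CTZ}, we use the coordinates $u=t-r$ and $v=t+r$. Let $E(t,R)=\int_0^Re\,r^{d-1}dr$, and let $\E(u,v)$ be the function $E(t,r)$ written in these coordinates. It vanishes on the axis, and the local energy identity reads
\begin{equation}\label{flux}
\p_v\E=r^{d-1}\Big(\psi_v^2+\frac{W(\psi)}{2r^2}\Big),\qquad
\p_u\E=-r^{d-1}\Big(\psi_u^2+\frac{W(\psi)}{2r^2}\Big).
\end{equation}
Given a vacuum $m$, we put $\chi:=r^{\frac{d-1}2}(\psi-m)$. When $m=0$,
\begin{equation}\label{chi}
4\p_u\p_v\chi=-r^{\frac{d-5}2}\big(c_d\psi+f(\psi)\big),\qquad c_d:=\tfrac14(d-1)(d-3).
\end{equation}

\section{Small amplitude theory and $\e$-regularity}

From now on we fix
\[
\al:=\ell-\tfrac14,\qquad\text{an integer }K\ge\tfrac D2+2,\qquad a:=K-\tfrac d2>\ell .
\]

\subsection{Small amplitude theory}

A H\"older bound at the axis is enough for continuation and for scattering.

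\begin{prop}\label{prop:small}
Let $\psi$ solve \eqref{eq} with admissible data.
\begin{itemize}
\item[(a)] If $T_+<\infty$, there is no $\delta>0$ such that $r^{-\al}\psi$ is bounded on $[T_+-\delta,T_+)\times(0,\delta]$.
\item[(b)] Let $T_+=\infty$. Suppose that for every $\e>0$ there are $t_1,\la_0>0$ with
\[
|\psi(t,r)|\le\e\min\big((r/\la_0)^\al,(\la_0/r)^{1/2}\big)\qquad\text{for }t\ge t_1 .
\]
Then $\psi$ scatters.
\end{itemize}
\end{prop}

\begin{proof}
Constants in this proof may depend on $\psi$ and $j$. Let $I$ be a time interval whose length is bounded below, and put $M(r)=\sup_I|\psi(\cdot,r)|$. In both cases $M$ will be bounded. For fixed $r$, the chain rule and the Gagliardo--Nirenberg inequality in $t$ give
\begin{equation}\label{moser}
\|\p_t^jN(\psi)\|_{L^2(I)}\lesssim M(r)^\gamma\sum_{i=1}^j\|\p_t^i\psi\|_{L^2(I)},\qquad j\ge1 .
\end{equation}
The function $w=\p_t^j\psi$ solves
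\begin{equation}\label{lin}
w_{tt}-w_{rr}-\frac{d-1}rw_r+\frac k{r^2}w=h
\end{equation}
with $h=-r^{-2}\p_t^jN(\psi)$.

(a) Suppose that such a $\delta$ exists. By smoothness and \eqref{strauss}, $|\psi|\lesssim\min(r^\al,1)$ on $[0,T_+)$. Since $\gamma\al\ge1$, we have $M(r)^\gamma\lesssim r$. Let $\mathcal N_j=\sum_{i=1}^j\|\p_t^i\psi\|_\HH$. The energy estimate for \eqref{lin} and \eqref{moser} give
\[
\mathcal N_j(t)^2\lesssim\mathcal N_j(0)^2+\int_0^t\mathcal N_j(s)^2\,ds,\qquad T_+/2\le t<T_+ .
\]
So every $\mathcal N_j$ is bounded, and $|\p_t^j\psi|\lesssim r^{-(d-2)/2}$ for $j\ge1$. Interpolate in $t$ between this bound, for very large $j$, and $|\psi|\lesssim r^\al$. This gives $|\p_t^j\psi|\lesssim r^{\ell-3/8}$ for $r\le1$ and all $j\ge0$. By \eqref{lift},
\[
|\Delta\p_t^j\Psi|\lesssim r^{-3/8}+r^{\ell-11/4}\lesssim r^{-7/4}.
\]
Integrating from the axis, we get $|\p_r\p_t^j\Psi|\lesssim r^{-3/4}$. Hence
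\begin{equation}\label{Psib}
\sup_t\ \sup_{r\le1}|\p_t^j\Psi|<\infty\qquad\text{for all }j\ge0 .
\end{equation}
The case $j=0$ contradicts Proposition~\ref{prop:lwp}.

(b) Let $L^2_R$ denote $L^2(I\times(R,2R),r^{d-1}dr\,dt)$, where $R\in2^\Z$ and $I=[t_1,t_2]$. Solutions of \eqref{lin} satisfy
\begin{equation}\label{LE}
\|w\|_{LE}:=\sup_I\|w\|_\HH+\sup_RR^{-\frac32}\|w\|_{L^2_R}\lesssim\|w(t_1)\|_\HH+\sum_RR^{\frac12}\|h\|_{L^2_R}.
\end{equation}
This is the standard local energy estimate for $r^{-\ell}w$ on $\R^{1+D}$. It comes from the multipliers $\p_t$ and $\frac r{r+R}(\p_r+\frac{D-1}{2r})$, see \cite{MS}.

The hypothesis gives $\sum_R\sup_{R<r<2R}M(r)\lesssim\e$. By \eqref{moser}, the bound $|N(\psi)|\lesssim M|\psi|$ and \eqref{LE},
\[
\sum_{i=0}^j\|\p_t^i\psi\|_{LE}\le C_j\sum_{i=0}^j\|\p_t^i\psi(t_1)\|_\HH+C_j\e\sum_{i=0}^j\|\p_t^i\psi\|_{LE}
\]
for all $t_2\ge t_1+1$. Given $j$, choose $\e$ so that the last term can be absorbed. We conclude that $\sup_{t\ge0}\|\p_t^j\psi\|_\HH<\infty$ for every $j$. Also, the sum in \eqref{LE} with $h=-r^{-2}N(\psi)$ is finite on $[t_1,\infty)$. Its tails tend to zero, so $\Psi$ scatters in $\dot H^1\times L^2(\R^D)$.

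The argument in (a) now gives \eqref{Psib} uniformly in large $t$. Interior elliptic estimates for the time derivatives of \eqref{lift} then bound all derivatives of $\Psi$ on $|x|\le\frac12$. For $r\ge\frac14$, solve \eqref{eq} for $\psi_{rr}$ and induct on the number of $r$-derivatives. This bounds all derivatives of $\psi$ of positive order in $L^2(r^{d-1}dr)$, uniformly in $t$. Thus $\nabla_{t,x}\Psi$ is bounded in every $H^s(\R^D)$, and interpolation gives scattering in every $H^s$.
\end{proof}

\subsection{Incoming waves}

A wave with very little energy can still focus at the origin. An $\e$-regularity theorem must therefore control the incoming part of the solution. This part propagates separately from the outgoing part, as in the work of Rauch and Reed \cite{RR}.

Fix a \emph{vertex} $t_0$, which may exceed $T_+$, and a vacuum $m$. For $\la>0$ consider the outgoing null segment
\[
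\Sigma_\la:=\{u=t_0-\la,\ t_0-\la/2\le v\le t_0\}.
\]
On it $\la/4\le r\le\la/2$. We call $\la$ \emph{available} if $\Sigma_\la\subset\{0\le t<T_+\}$, that is, if $t_0-3\la/4\ge0$ and $t_0-\la/2<T_+$. For such $\la$ define the scale invariant quantities
\begin{align*}
A(\la)&:=\big(\la^{2-d}\E(t_0-\la,t_0)\big)^{\frac12}+\sup_{\Sigma_\la}|\psi-m|,\\
B(\la)&:=\la^a\|\p_v^K\chi\|_{L^2(\Sigma_\la,dv)},\qquad Y(\la):=A(\la)+B(\la).
\end{align*}

\begin{lemma}\label{lem:in}
Let $\la<\La$ be available. Suppose that, for some number $\bar A$,
\[
\tilde A(\mu):=A(\mu)(1+A(\mu))^{K(K+1)}\le\bar A\,(\mu/\la)^\ell\qquad\text{for }\la\le\mu\le\La .
\]
Then $B(\la)\le2(\la/\La)^aB(\La)+C\bar A$.
\end{lemma}

\begin{proof}
We may take $t_0=0$ and $m=0$. Let $\psi_\mu(y)$ be the value of $\psi$ at $(u,v)=(-\mu,\mu y)$, for $y\in[-\frac12,0]$. Then $\|\psi_\mu\|_\infty\le A(\mu)$ and $\|\psi_\mu\|_{H^K}\lesssim A(\mu)+B(\mu)$. Moser's inequality and interpolation give
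\[
\|c_d\psi_\mu+f(\psi_\mu)\|_{H^{K-1}}\lesssim(1+A)^{K+1}\|\psi_\mu\|_{H^{K-1}}\lesssim\tilde A+\tilde A^{\frac1K}B^{1-\frac1K},
\]
where $A,\tilde A,B$ are evaluated at $\mu$. Put $b(\mu)=\mu^{-a}B(\mu)$ and $b_*=\sup_{[\la,\La]}b$. Apply $\p_v^{K-1}$ to \eqref{chi} and integrate in $u$. The $v$-intervals of the segments $\Sigma_\mu$ increase with $\mu$, so Minkowski's inequality gives
\begin{align*}
b_*&\le b(\La)+C\int_\la^\La\Big(\mu^{-a}\tilde A(\mu)+\big(\mu^{-a}\tilde A(\mu)\big)^{\frac1K}b_*^{1-\frac1K}\Big)\frac{d\mu}\mu\\
&\le b(\La)+C\la^{-a}\bar A+C(\la^{-a}\bar A)^{\frac1K}b_*^{1-\frac1K}.
\end{align*}
In the second line we used $a>\ell$. Young's inequality yields $b_*\le2b(\La)+C\la^{-a}\bar A$.
\end{proof}

The next lemma supplies the initial bound for Lemma~\ref{lem:in} at large times.

\begin{lemma}\label{lem:far}
Let $\psi$ have admissible data and $T_+=\infty$, and let $m=\psi_0(\infty)$. Then $\p_v^K\chi$ is square integrable on the ray $\{u=-1,\ v\ge1\}$.
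\end{lemma}

\begin{proof}
We may take $m=0$. We show by induction on $j\ge1$ that $\p_v^j\chi$ is bounded in $L^2$ on the rays $\{u=u_0,\ v\ge-u_0\}$, uniformly in $u_0\le-1$. On such a ray $r\ge|u_0|$. For $j=1$, \eqref{flux}, \eqref{strauss} and Hardy's inequality bound both $\p_v\chi$ and $\chi/r$.

Let $j\ge2$. By the inductive hypothesis and Sobolev embedding, $\p_v^i\psi$ is bounded for $i\le j-2$. Apply $\p_v^{j-1}$ to \eqref{chi}. In each term on the right, put the factor with the most derivatives in $L^2$, using $\chi/r$ if no derivative falls on $\psi$. The $L^2$ norm of the right side is then $O(|u_0|^{-2})$, which is integrable in $u_0$. At $t=0$ we have $\p_v^j\chi\in L^2(1,\infty)$, by admissibility and the equation. Integration in $u$ completes the induction.
\end{proof}

\subsection{The $\e$-regularity theorem}

The following result is proved in Section~\ref{sec:eps}.

\begin{thm}\label{thm:eps}
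There is $\e_0>0$ with the following property. Let $\psi$ solve \eqref{eq} with admissible data, let $m$ be any vacuum, and let $\la_0\le t_0$ be available. If $Y(\la_0)\le\e_0$, then
\[
A(\la)\lesssim(\la/\la_0)^\al\,Y(\la_0)\qquad\text{for all available }\la\le\la_0 .
\]
In particular, if $0<r\le\la_0/2$ and $t_0-r<T_+$, then
\begin{equation}\label{holder}
|\psi(t_0-r,r)-m|\lesssim(r/\la_0)^\al\,Y(\la_0).
\end{equation}
\end{thm}

The hypothesis places no restriction on the amplitude of $\psi$ near the axis. We will need the following version of the theorem for free waves.

\begin{lemma}\label{lem:free}
Let $\Phi$ be a radial free wave of finite energy on $\R^{1+D}$, and let $w=r^\ell\Phi$. Suppose that on the cone $u=-1$ we have $|w|\le r^{-(d-2)/2}$ for $-1<v<0$, and $\|w\|_{H^K(-\frac12<v<0)}\le1$. Then $|\Phi|+|\nabla_{t,r}\Phi|\lesssim1$ on $\{-\frac14<u<v<0\}$.
\end{lemma}

\begin{proof}
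Put $\beta=\frac{D-3}2$. Suppose first that $\Phi$ has bounded frequency, and let $h(t)=\Phi(t,0)$. The Fourier representation of $\Phi$ gives the plane wave formula
\begin{equation}\label{plane}
\Phi(t,r)=c\int_{-1}^1h(t+ry)(1-y^2)^\beta\,dy .
\end{equation}
Let $G(v)$ be the value of $r^{D-2}\Phi$ on $u=-1$. Then \eqref{plane} becomes
\[
G(v)=c\int_{-1}^v(v-s)^\beta(1+s)^\beta h(s)\,ds .
\]
Inverting this Abel integral, we get
\begin{equation}\label{abel}
(1+s)^\beta h(s)=c'\begin{cases}\p_s^{\frac{D-1}2}G(s),&D\text{ odd},\\[3pt] \p_s^{\frac D2}\int_{-1}^s(s-v)^{-\frac12}G(v)\,dv,&D\text{ even}.\end{cases}
\end{equation}
For general $\Phi$ we truncate in frequency. By the radial Sobolev inequality the truncations converge locally uniformly on $r>0$, and their functions $G$ converge in $L^1(-1,0)$. So \eqref{abel} defines a distribution $h$ on $(-1,0)$, and \eqref{plane} holds for $-1<u<v<0$ in the sense of distributions in $t$.

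By hypothesis $G$ is bounded on $(-1,0)$ and bounded in $C^{K-1}(-\frac12,0)$, where $K-1\ge\frac D2+1$. Split $G$ into a part supported in $v\le-\frac38$ and a part supported in $v>-\frac12$. Then \eqref{abel} gives $\|h\|_{C^1(-1/4,0)}\lesssim1$, and \eqref{plane} gives the claim.
\end{proof}

\section{Exterior estimates}\label{sec:ext}

The linear input in \cite{KLLS} is the following estimate from \cite{KLLS2}. For odd $D$, the energy that a radial free wave sends into $\{r>R+|t|\}$ controls its data on $r>R$, modulo a finite dimensional space of powers of $r$. Among the solutions generated by this space, only the multiples of $r^{2-D}$ stay bounded in time. In even dimensions the estimate fails already for $R=0$, see \cite{CKS}.

We use instead a weighted inequality for time averages, which holds in all dimensions. Let $Z$ be a separable Hilbert space and $\Omega$ a self-adjoint operator on $Z$. In the application, $\Omega$ is the time frequency. Put $\nu=\frac{D-2}2$, so that $\nu^2-\frac14=c_d+k$. Consider the equation
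\begin{equation}\label{ode}
z''+\Omega^2z-\frac{\nu^2-\frac14}{r^2}z=g
\end{equation}
for $Z$-valued functions of $r>0$. We say that \eqref{ode} holds if it holds in distributions after applying each spectral projection $\Pi_j=\mathbf 1_{[1/j,j]}(|\Omega|)$.

The homogeneous solution $r^{\frac12-\nu}z_0$, with $z_0\in\ker\Omega$, corresponds to $r^{2-D}$. The next lemma shows that it is the only obstruction to an estimate. The inequality is of the Carleman type used to exclude embedded eigenvalues, see \cite{Kato} and \cite[\S14.7]{Hor}. What matters for us is that it is uniform in the frequency, down to zero.

\begin{lemma}\label{lem:ext}
Let $\tau\ge1$ and $|\tau-\nu|\ge\frac14$. Let $z\in L^2((0,\infty);Z)$ solve \eqref{ode}. Suppose that $z$ and $g$ vanish near $r=0$, that $z(r)\perp\ker\Omega$, and that $r^{\tau+1}g\in L^2$. Then
\[
\tau\,\|r^{\tau-1}z\|_{L^2(dr)}\le5\,\|r^{\tau+1}g\|_{L^2(dr)} .
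\]
\end{lemma}

\begin{proof}
Since $z\perp\ker\Omega$, we have $\|\Pi_jz\|\uparrow\|z\|$. So we may assume $1/j\le|\Omega|\le j$. Then $z''\in L^2$, and hence $\eta:=(\|z'\|^2+\|\Omega z\|^2)^{1/2}$ lies in $L^2$. The equation gives $|\eta'|\le C_jr^{-2}\eta+\|g\|$. Since $\eta\to0$ along a sequence, Gronwall's inequality gives $\eta(r)\le C_j'\int_r^\infty\|g\|$ for $r\ge1$. By Hardy's inequality, $r^\tau z$, $r^\tau z'$ and $r^\tau\Omega z$ lie in $L^2$. We use only the finiteness of these norms.

Put $r=e^y$, $\fy=r^{\tau-\frac12}z$ and $\Gamma=r^{\tau+\frac32}g$. Then
\[
\fy_{yy}-2\tau\fy_y+(\tau^2-\nu^2+e^{2y}\Omega^2)\fy=\Gamma .
\]
From here on norms are taken in $L^2(dy;Z)$. The functions $\fy$, $\fy_y$ and $e^y\Omega\fy$ have finite norm, so all boundary terms below vanish along a sequence $y\to\infty$. Pairing the equation with $\fy_y$ gives
\[
2\tau\|\fy_y\|^2+\|e^y\Omega\fy\|^2=-\operatorname{Re}\langle\Gamma,\fy_y\rangle .
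\]
Hence $\|\fy_y\|\le\|\Gamma\|/(2\tau)$ and $\|e^y\Omega\fy\|^2\le\|\Gamma\|^2/(2\tau)$. Pairing with $\fy$ gives
\[
(\tau^2-\nu^2)\|\fy\|^2=\operatorname{Re}\langle\Gamma,\fy\rangle+\|\fy_y\|^2-\|e^y\Omega\fy\|^2 .
\]
As $|\tau^2-\nu^2|\ge\tau/4$, we obtain $\frac\tau4\|\fy\|^2\le\|\Gamma\|\|\fy\|+\frac1{2\tau}\|\Gamma\|^2$. Therefore $\tau\|\fy\|\le(2+\sqrt6)\|\Gamma\|$, which is the claim.
\end{proof}

\section{Rigidity argument}\label{sec:rig}

This section shows that a solution of bounded energy spends most of its time near the vacuum. No boundary condition at $r=0$ is used.

\begin{thm}[Rigidity]\label{thm:rig}
Let $\psi_n$ be smooth solutions of the differential equation in \eqref{eq} on $[0,T_n]\times(0,R_n]$, where $T_n,R_n\to\infty$. Suppose that, for a fixed constant $C$,
\begin{equation}\label{class}
|\psi_n|\le Cr^{-\frac{d-2}2},\qquad\sup_t\int\big((\p_t\psi_n)^2+(\p_r\psi_n)^2\big)r^{d-1}dr\le C .
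\end{equation}
Then $\frac1{T_n}\int_0^{T_n}|\psi_n(t,r)|\,dt\to0$ for every $r>0$.
\end{thm}

The proof has three steps. We pass to an invariant measure, improve the decay of time differences by induction, and identify the limit.

\subsection{Rigidity argument. Step I: an invariant measure}

Extend $\psi_n$ to be constant in $t$ outside $[0,T_n]$, and cut it off smoothly on $R_n/2\le r\le R_n$. Then \eqref{class} holds on $\R\times(0,\infty)$ with a larger $C$. Let $\X$ be the set of all continuous functions on $\R\times(0,\infty)$ that satisfy these two bounds, with weak derivatives and an essential supremum. Its elements are uniformly $C^{1/2}$ on compact sets. So $\X$ is a compact metrizable space under locally uniform convergence, and the time shifts $\sigma_t$ act continuously on it.

Following Krylov and Bogolyubov, put
\[
\PP_n:=\frac1{T_n}\int_0^{T_n}\delta_{\sigma_t\psi_n}\,dt .
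\]
Let $\PP$ be a weak limit point of these measures. It is shift invariant. The weak form of the equation, against any fixed test function, is a continuous functional on $\X$. It vanishes outside a set of $\PP_n$-measure $O(1/T_n)$. So $\PP$-almost every $\psi\in\X$ is a distributional solution. Since $\psi\mapsto|\psi(0,r)|$ is continuous on $\X$, it suffices to prove that $\PP=\delta_0$.

Let $Z=L^2(\X,\PP;\mathbb C)$. The shifts induce a strongly continuous unitary group $e^{it\Omega}$ on $Z$. Fix $h>0$, and define $z(r),g(r)\in Z$ by
\begin{align*}
z(r)(\psi)&=r^{\frac{d-1}2}\big(\psi(h,r)-\psi(0,r)\big),\\
g(r)(\psi)&=r^{\frac{d-5}2}\big(N(\psi(h,r))-N(\psi(0,r))\big).
\end{align*}
By \eqref{class}, $z\in L^2((0,\infty);Z)\cap H^1_{\rm loc}$. This square integrability expresses the absence of radiation. Also $z(r)\perp\ker\Omega$, because $z(r)$ lies in the range of $e^{ih\Omega}-1$. Thus taking a time difference removes the Newtonian term.

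By \eqref{chi}, we have in distributions
\[
\big(\p_t^2-\p_r^2+(\nu^2-\tfrac14)r^{-2}\big)e^{it\Omega}z=-e^{it\Omega}g .
\]
After applying $\Pi_j$ we may replace $\p_t^2$ by $-\Omega^2$. So \eqref{ode} holds.

\subsection{Rigidity argument. Step II: asymptotics at $r=\infty$}

Fix $r_0>0$. In Steps II and III constants may depend on $r_0$ and $h$, but not on $\tau$. For $r\ge r_0/2$ we have $|N'(\psi)|\lesssim r^{-1/2}$ by \eqref{class}, and therefore
\[
\|g(r)\|\lesssim r^{-5/2}\|z(r)\| .
\]
Let $\zeta$ be smooth, equal to $0$ for $r\le r_0/2$ and to $1$ for $r\ge r_0$. Then $\tilde z=\zeta z$ solves \eqref{ode} with right side $\zeta g+2\zeta'z'+\zeta''z$. Since $\nu\in\frac12\Z$, Lemma~\ref{lem:ext} applies for $\tau=\frac54,\frac74,\frac94,\dots$ and gives
\begin{equation}\label{ind}
\tau\|r^{\tau-1}\tilde z\|_{L^2}\le C\|r^{\tau-\frac32}\tilde z\|_{L^2}+Cr_0^\tau
\end{equation}
whenever the right side is finite. It is finite for $\tau=\frac54$, because $z\in L^2$. Each application gains half a power of $r$. By induction, $r^\tau\tilde z\in L^2$ for all $\tau$.

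\subsection{Rigidity argument. Step III: nonexistence of a nonzero limit}

For large $\tau$, the first term on the right of \eqref{ind} is finite and can be absorbed. Hence
\[
\|(r/r_0)^{\tau-1}\tilde z\|_{L^2}\lesssim1/\tau .
\]
Letting $\tau\to\infty$ shows that $z=0$ for $r>r_0$. Since $r_0$ is arbitrary, $z\equiv0$. Apply this for all rational $h>0$ and use the invariance of $\PP$. It follows that $\PP$-almost every $\psi$ is independent of time. By \eqref{class} and Lemma~\ref{lem:static}, such a $\psi$ vanishes. So $\PP=\delta_0$, and Theorem~\ref{thm:rig} is proved.\qed

\section{$\e$-regularity and proofs of the main theorems}\label{sec:eps}

\subsection{The origin does not store energy}

\begin{prop}\label{prop:axis}
Fix a compact interval $I$ and $\rho>0$. Let $\psi_n$ be solutions on $I\times[0,\rho]$ that are smooth up to the axis and equal to some vacuum there. Suppose that $\e_n\to0$ and
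\[
\sup_IE_n(t,\rho)\le\e_n^2,\qquad|\psi_n|\lesssim\e_nr^{-\frac{d-2}2}.
\]
Then
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \e_n^{-2}\int_IE_n(t,\delta)\,dt=0 .
\]
\end{prop}

\begin{proof}
We omit the index on $\psi_n$. By Hardy's inequality and the bound at $r=\rho$,
\begin{equation}\label{hardy}
\int_0^\rho\Big(e+\frac{\psi^2}{r^2}\Big)r^{d-1}dr\lesssim\e_n^2 .
\end{equation}
Let $R\le\rho/2$, and let $\zeta_R\ge0$ be a standard cutoff, equal to $1$ on $[0,R]$ and to $0$ on $[2R,\infty)$. Integration by parts gives the virial identity
\begin{multline*}
-\frac d{dt}\int\zeta_R\,\psi_t\Big(r\psi_r+\frac{d-1}2\psi\Big)r^{d-1}dr\\
=\int\zeta_R\Big(e+(d-1)\frac{q(\psi)}{r^2}\Big)r^{d-1}dr+O\Big(\int_R^{2R}\Big(e+\frac{\psi^2}{r^2}\Big)r^{d-1}dr\Big),
\end{multline*}
where $q(\psi)=\frac12\psi f(\psi)-W(\psi)$. For (WM), $|q|\lesssim\min(|\psi|,\psi^4)$. For (YM), $q=\frac d4\psi^3(\psi-2)$. So in both cases $q\ge-C\min(|\psi|,|\psi|^3)$.

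Integrate over $I$ and average over dyadic $R\in[\delta,\delta^{1/2}]$. The annuli $(R,2R)$ are disjoint, so \eqref{hardy} gives
\begin{equation}\label{vir}
\int_IE_n(t,\delta)\,dt\lesssim\Big(\delta^{\frac12}+\frac{|I|}{|\log\delta|}\Big)\e_n^2+\int_I\int_0^\rho\min(|\psi|,|\psi|^3)\,r^{d-3}dr\,dt .
\end{equation}
Put $\la_n=\e_n^{2/(d-2)}$ and $\tilde\psi_n(t,r)=\psi_n(\la_nt,\la_nr)$. Up to a time shift, these functions satisfy the hypotheses of Theorem~\ref{thm:rig} with $T_n=|I|/\la_n$ and $R_n=\rho/\la_n$. The last term in \eqref{vir} equals
\[
\e_n^2|I|\int_0^{R_n}\Big(\frac1{T_n}\int_{I/\la_n}\min(|\tilde\psi_n|,|\tilde\psi_n|^3)\,dt\Big)r^{d-3}dr .
\]
The integrand tends to zero for each $r$, by Theorem~\ref{thm:rig}. It is bounded by $C\min(r^{\frac d2-2},r^{-\frac d2})$, which is integrable because $d\ge3$. So this term is $o(\e_n^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eps}}

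We normalize $t_0=0$, $\la_0=1$ and $m=0$. For $0<\theta\le1$ let
\[
\mathcal T_\theta:=\{-1\le u\le v\le0,\ t\le-\theta/2\}.
\]
The solution exists on $\mathcal T_\theta$ when the scale $\theta$ is available. By \eqref{flux}, $\E(u,v)\le\E(-1,v)\le\E(-1,0)$ on this set. Join $(u,v)$ to $(-1,v)$ and then to $(-1,0)$ by null segments. Along this path $r$ increases, so \eqref{flux} and Cauchy--Schwarz give
\begin{equation}\label{apriori}
\E\le A(1)^2,\qquad|\psi|\lesssim A(1)r^{-\frac{d-2}2}\qquad\text{on }\mathcal T_\theta .
\end{equation}
In particular,
\begin{equation}\label{crude}
A(\mu)\lesssim\mu^{-\frac{d-2}2}A(1)\qquad\text{for }\theta\le\mu\le1 .
\end{equation}
The main step is to improve \eqref{crude} to the decay rate of free waves.

\begin{lemma}\label{lem:improve}
There is a constant $C_0$ with the following property. For each $\theta\in(0,\frac18)$ there is $\e(\theta)>0$ such that every solution on $\mathcal T_\theta$ with $Y(1)\le\e(\theta)$ satisfies
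\[
A(\mu)\le C_0\mu^\ell Y(1)\qquad\text{for }\theta\le\mu\le1 .
\]
\end{lemma}

\begin{proof}
The case $Y(1)=0$ is covered by \eqref{crude}. Fix $\theta$, and let $\psi_n$ be solutions on $\mathcal T_\theta$ with $0<\e_n:=Y_n(1)\to0$. It suffices to show that, along a subsequence,
\begin{equation}\label{goal}
\limsup_{n\to\infty}\ \sup_{\theta\le\mu\le1}\frac{A_n(\mu)}{\e_n\mu^\ell}\le C,
\end{equation}
with $C$ independent of $\theta$ and of the sequence. By \eqref{crude} we may restrict to $\mu\le\frac1{16}$.

\emph{The limit.} Put $w_n=\psi_n/\e_n$. By \eqref{flux} and \eqref{apriori}, these functions are bounded and equicontinuous on $\mathcal T_\theta\cap\{r\ge\delta\}$ for each $\delta>0$. Along a subsequence they converge there uniformly to a function $w$. Moreover
\[
f(\psi_n)/\e_n\to kw,\qquad W(\psi_n)/\e_n^2\to kw^2/2
\]
uniformly on the same sets. Thus $w$ solves \eqref{lin} with $h=0$ for $r>0$, and its $\HH$-norm on the time slices of $\mathcal T_\theta$ is bounded.

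The function $\Phi=r^{-\ell}w$ is then a free wave of bounded energy away from the axis of $\R^{1+D}$. The axis is removable since $D\ge3$. Extend the data of $\Phi$ at $t=-\frac12$ from the ball $r\le\frac12$ to $\R^D$. By finite speed of propagation, $\Phi$ is the restriction to $\mathcal T_\theta$ of a global free wave of finite energy. The hypotheses of Lemma~\ref{lem:free} hold up to a constant, by \eqref{apriori} and $Y_n(1)=\e_n$. Hence
\begin{equation}\label{wb}
|w|\lesssim r^\ell,\qquad|w_v|\lesssim r^{\ell-1}\qquad\text{on }\mathcal T_\theta\cap\{u>-\tfrac14\}.
\end{equation}
This proves \eqref{goal} for the part $\sup_{\Sigma_\mu}|\psi_n|$ of $A_n$.

\emph{Convergence of the energy.} The functions $w_n$ are bounded in $H^K(\Sigma_1)$, so they converge in $C^1(\Sigma_1)$. Integrate \eqref{chi} in $u$, starting from $\Sigma_1$. This shows that $\p_vw_n\to w_v$ uniformly on $\mathcal T_\theta\cap\{v\ge-\frac12,\ r\ge\delta\}$.

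Let $\theta\le\mu\le\frac18$ and $\delta<\theta/4$. For $\mu<\mu'<2\mu$, \eqref{flux} gives
\[
\E_n(-\mu,0)\le\E_n(-\mu',0)=E_n(-\mu'+\delta,\delta)+\int_{-\mu'+2\delta}^0\Big((\p_v\psi_n)^2+\frac{W(\psi_n)}{2r^2}\Big)r^{d-1}dv,
\]
where the integral is taken along $u=-\mu'$. Divide by $\e_n^2$ and average over $\mu'$. By the uniform convergence and \eqref{wb}, the limit of the last term is at most $C\mu^{2\ell+d-2}$, with $C$ independent of $\delta$.

To the first term we apply Proposition~\ref{prop:axis}, with $I=[-\frac14,-\frac\theta2]$ and $\rho=\frac\theta2$. Its hypotheses are given by \eqref{apriori}. Letting $n\to\infty$ and then $\delta\to0$, we obtain
\[
\limsup_{n\to\infty}\e_n^{-2}\E_n(-\mu,0)\le C\mu^{2\ell+d-2}.
\]
Use this for the finitely many values $\mu=2^j\theta\le\frac18$. Since $\E_n(-\mu,0)$ is monotone in $\mu$, \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
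Suppose that $\theta$ is available and $Y(1)\le\min(\e(\theta),1/C_0)$. By Lemma~\ref{lem:improve}, the hypothesis of Lemma~\ref{lem:in} holds with $\la=\theta$, $\La=1$ and $\bar A=C\theta^\ell Y(1)$. Since $a>\ell$, the two lemmas give
\[
Y(\theta)\le C_1\theta^\ell Y(1),
\]
with $C_1$ independent of $\theta$. Fix $\theta\in(0,\frac18)$ with $C_1\theta^{1/4}\le1$, and put $\e_0=\min(\e(\theta),1/C_0)$. By scaling and induction, $Y(\theta^j)\le\theta^{j\al}Y(1)$ as long as $\theta^j$ is available. For available $\la\in(\theta^{j+1},\theta^j]$, apply \eqref{crude} at the scale $\theta^j$. Finally, \eqref{holder} follows because the point $(t,r)=(t_0-r,r)$ lies on $\Sigma_{2r}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A} and Theorem~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume $E>0$. We use the vacuum $m=\psi_0(\infty)$. By \eqref{strauss} and conservation of energy, $A(\mu)\lesssim E^{1/2}\mu^{-(d-2)/2}$ for every vertex and every available $\mu$. Given a small $\e>0$, put $\la_0=(E/\e^2)^{1/(d-2)}$. Then $A(\mu)\lesssim\e$ for $\mu\ge\la_0$, and Lemma~\ref{lem:in} gives
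\begin{equation}\label{start}
Y(\la_0)\lesssim\e+\la_0^a\,\|\p_v^K\chi\|_{L^2(\Sigma_\La)}
\end{equation}
whenever $\la_0<\La$ are available.

Suppose that $T_+=\infty$, and take $\La=t_0+1$. Then $\Sigma_\La$ lies on the ray $u=-1$, in the region $v\ge(t_0-1)/2$. By Lemma~\ref{lem:far}, the last term in \eqref{start} tends to zero as $t_0\to\infty$. So there is $t_1\ge\la_0$ such that $Y(\la_0)\lesssim\e$ for all $t_0\ge t_1$. If $\e$ is small, \eqref{holder} with $t_0=t+r$ gives
\begin{equation}\label{late}
|\psi(t,r)-m|\lesssim\e(r/\la_0)^\al\qquad\text{for }t_1\le t<T_+,\quad0<r\le\la_0/2 .
\end{equation}
Letting $r\to0$ shows that $m=0$. For $r\ge\la_0/2$, \eqref{strauss} gives $|\psi|\lesssim\e(\la_0/r)^{1/2}$. Since $\e$ is arbitrary, $\psi$ scatters by Proposition~\ref{prop:small}(b).

Now let $(\psi_0,\psi_1)=(m,0)$ for $r\ge R$, and fix a small $\e$ depending only on the equation. Suppose that $T_+>t_1:=\max(3R,\la_0)$. Let $t_1\le t<T_+$ and $0<r\le\la_0/2$, and take $t_0=t+r$ and $\La=t_0+R$. Both $\la_0$ and $\La$ are available. The segment $\Sigma_\La$ lies on $u=-R$, where $\chi=0$ by finite speed of propagation. So \eqref{start} gives $Y(\la_0)\le\e_0$, and \eqref{late} holds again. Thus $m=0$, and $T_+=\infty$ by Proposition~\ref{prop:small}(a).
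\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $T=T_+$, take the vertex $t_0=T$, and put
\[
\mathfrak e(\mu):=\mu^{2-d}\E(T-\mu,T)=\mu^{2-d}E(T-\mu/2,\mu/2).
\]
If $T-\mu/2\le t<T$, then $E(T-\mu/2,\mu/2)\le E(t,\mu)$ by \eqref{flux}. Hence
\begin{equation}\label{eQ}
\int_{2(T-t)}^T\mathfrak e(\mu)\frac{d\mu}\mu\le\int_0^\infty\mu^{1-d}E(t,\mu)\,d\mu=\frac{Q(t)}{d-2}.
\end{equation}
Suppose that $Q(t_n)\le\delta|\log(T-t_n)|$ along a sequence $t_n\to T$. We show that this is impossible if $\delta$ is below a constant that depends only on the equation.

Put $s_n=2(T-t_n)$. Apply the one-sided Hardy--Littlewood maximal inequality, in the variable $\log\mu$, to $\mathfrak e\mathbf 1_{[s_n,T]}$. By \eqref{eQ}, the maximal function exceeds $4\delta$ on a set of measure at most $\frac14|\log(T-t_n)|$. So for large $n$ there is $\la=\la_n\in[s_n,s_n^{1/2}]$ such that
\[
\int_\la^\mu\mathfrak e(\mu')\frac{d\mu'}{\mu'}\le4\delta\log\frac\mu\la\qquad\text{for }\la\le\mu\le T .
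\]
Since $\mu^{d-2}\mathfrak e(\mu)$ is nondecreasing, it follows that
\[
\mathfrak e(\mu)\lesssim\delta\Big(1+\log\frac\mu\la\Big)\qquad\text{for }\la\le\mu\le T/2 .
\]

By \eqref{flux}, $W(\psi)\lesssim\delta$ at some point of $\Sigma_\la$. At that point $\psi$ is within $C\delta^{1/2}$ of a vacuum $m_n$. Also by \eqref{flux}, the oscillation of $\psi$ on $\Sigma_\mu$ is $O(\mathfrak e(\mu)^{1/2})$. Its oscillation on the cone $v=T$, between $\Sigma_\mu$ and $\Sigma_{2\mu}$, is $O(\mathfrak e(2\mu)^{1/2})$. We sum these bounds over dyadic scales. With respect to the vacuum $m_n$, this gives
\[
A(\mu)\lesssim\delta^{\frac12}\Big(1+\log\frac\mu\la\Big)^{\frac32}\qquad\text{for }\la\le\mu\le\La:=T/4 .
\]
So Lemma~\ref{lem:in} applies with $\bar A=C\delta^{1/2}$. The solution is smooth on the fixed segment $\Sigma_\La$. Therefore $|m_n|$ and $B(\La)$ are $O(|\log\la_n|^{3/2})$, and $(\la_n/\La)^aB(\La)\to0$. We conclude that
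\[
Y(\la_n)\le C\delta^{\frac12}+o(1).
\]

If $\delta$ is small, we can fix $n$ with $Y(\la_n)\le\e_0/2$. At this fixed scale $Y$ depends continuously on the vertex. So $Y(\la_n)\le\e_0$ for all $t_0$ in a neighborhood of $T$. Now \eqref{holder}, with $t_0=t+r$, bounds $r^{-\al}|\psi(t,r)-m_n|$ for all $t<T$ close to $T$ and all small $r$. Letting $r\to0$ gives $m_n=0$. This contradicts Proposition~\ref{prop:small}(a).
\end{proof}

\end{document}
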